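# Homological Mirror Symmetry for Calabi–Yau 3-Folds in Minuscule Schubert Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** There are twelve families of smooth Calabi–Yau 3-folds of Picard number one which are complete intersections in minuscule Schubert varieties. We prove homological mirror symmetry for eleven of them: the derived category of the generic member is the split-closed Fukaya category of the mirror predicted by conifold transitions. In particular, the Pfaffian and Grassmannian 3-folds are mirror to a single symplectic manifold, and so are Miura's 3-fold of degree 33 and its Fourier–Mukai partner of degree 21.

*Mathematics Subject Classification:* 14J32; 14J33; 14M15; 53D37

## 1 Introduction

Kontsevich's conjecture [17] identifies the derived category of a Calabi–Yau manifold with the Fukaya category of its mirror. After Seidel's work on the quartic surface [25], it was proved for hypersurfaces in projective space [26], for Greene–Plesser pairs [27], and for a large class of Batyrev pairs [12]. For Batyrev–Borisov pairs it has been established at the large volume limit [18]. All these examples come from toric mirror constructions.

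Beyond toric geometry, mirrors have been predicted through conifold transitions, for complete intersections in Grassmannians [5] and in minuscule Schubert varieties [21]. Two of the predicted families have a second point of maximally unipotent monodromy. They belong to the linear section $G(2,7)(1^7)$, studied by Rødland [22], and to Miura's linear section $\boldsymbol\Sigma(1^9)$ of a Schubert variety of the Cayley plane. Kontsevich's conjecture then predicts Fourier–Mukai partners. These have been found by algebraic methods: the Pfaffian 3-fold of degree 14 [6, 19], and a 3-fold $Z\subset\mathbb P^8$ of degree 21 [16]. As far as we know, the symplectic statement behind the predictions has remained open in both cases.

In this paper we prove it. Let $\Lambda$ be the Novikov field over $\mathbb C$.

**Main results 1.1** (Theorem 5.2 and Corollary 5.3). *Let $X$ be a general member of one of the following families.*

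1. *The five complete intersection Calabi–Yau 3-folds in projective spaces, and*
$$G(2,5)(1^2,3),\quad G(2,5)(1,2^2),\quad G(2,6)(1^4,2),\quad OG(5,10)(1^6,2),\quad G(2,7)(1^7),\quad \boldsymbol\Sigma(1^9).$$
2. *The 3-fold $Z$, and the intersection $X_{25}$ of two translates of $G(2,5)$ in $\mathbb P^9$.*

*There is a smooth projective 4-fold $N\to\mathbb P^1$, whose general fiber $M$ is a Calabi–Yau 3-fold, and a nonempty open cone $\mathcal C$ of ample classes on $N$, with the following property. If a Kähler form $\omega$ on $M$ represents a very general class of $\mathcal C$, then*
$$D^\pi\mathrm{Fuk}(M,\omega)\simeq D^b\mathrm{Coh}(X_\omega),$$
*where $X_\omega$ is a generic deformation of $X$ over $\Lambda$. In case (1), $M$ is birational to the conjectural mirror of [5, 21]. The same $(M,\omega)$ serves for $\boldsymbol\Sigma(1^9)$ and $Z$, and the mirror of $G(2,7)(1^7)$ also serves for the Pfaffian 3-fold.*

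Case (1) contains every family of Picard number one in Miura's classification except $G(3,6)(1^6)$, which we do not treat. We also do not treat the Fukaya category of $X$ itself, and we determine the mirror map only to leading order.

We follow the strategy of Seidel and Sheridan: compute in the complement of a divisor, and then deform. Our Lagrangian spheres are modelled on Abouzaid's [1]. Similar twists of a positive real locus appear in [4, 12]. Three further ingredients make the non-toric cases accessible.

First, we write the mirrors as level sets of Brown's cellular functions on $M_{0,n}$ [8]. That the associated sequences satisfy Calabi–Yau equations for $n=7$ was observed in [20]. Second, we degenerate $X$ to a Stanley–Reisner scheme of associahedra, which is unobstructed by a theorem of Christophersen and Ilten [10]. Third, we detect each first-order deformation by moving a torus across a boundary divisor. This avoids any computation of skeleta or symplectic cohomology.

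Section 2 collects the facts we need on associahedra, Stanley–Reisner rings and Fukaya categories. Section 3 lists the mirror pairs and constructs $M$. Section 4 contains the Floer computations, and Section 5 proves the main results.

## 2 Preliminaries

### 2.1 Cellular data

A *block* consists of a variety $Y\subset\overline Y$, functions $u_v$ indexed by the vertex set $V$ of a simplicial sphere $K$, degrees $d_v$, and a top form $\Omega$. We use two kinds.

(a) For $k\ge2$, the block $[k]$ has $Y=\{u_1+\dots+u_k=1\}\subset\overline Y=\mathbb P^{k-1}$. Here $K$ is the boundary of a simplex, $d_v=1$, and $\Omega=\bigwedge_{i<k} d\log(u_i/u_k)$.

(b) Let $5\le n\le7$, and let $\gamma$ be a 2-regular graph on $\mathbb Z/n$ with no edge $\{i,i+1\}$. Label the sides of an $n$-gon by $\mathbb Z/n$, and let $K$ be the complex of non-crossing diagonals. A diagonal $v$ cuts off a set of sides $S=\{i+1,\dots,j\}$. Put
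$$u_v=\frac{(z_i-z_{j+1})(z_{i+1}-z_j)}{(z_i-z_j)(z_{i+1}-z_{j+1})},\qquad d_v=|S|-1-\#\{\text{edges of }\gamma\text{ in }S\}\in\{1,2\}.$$
The variety $Y\subset\overline Y=\overline M_{0,n}$ is the complement of those boundary divisors which do not correspond to diagonals. The form $\Omega$ is induced by $\prod dz_i/(z_i-z_{i+1})$. We have
$$\prod_v u_v^{d_v}=\pm\prod_i(z_i-z_{i+1})\Big/\prod_{\{i,j\}\in\gamma}(z_i-z_j).$$

In a product of blocks, $K$ is the join of the spheres of the factors.

**Definition 2.1.** A *cellular datum* is a four-dimensional product of blocks such that the subcomplex $K^{\rm ev}$ spanned by the vertices with $d_v=2$ is a forest. We put $f=\prod u_v^{d_v}$.

The following facts are clear for (a), and are proved in [7, 8] for (b). The map $u\colon Y\to\mathbb C^V$ is a closed embedding. The divisors $\{u_v=0\}$ have normal crossings, with dual complex $K$. The units on $Y^\circ=Y\cap(\mathbb C^*)^V$ are monomials. The set $Q=Y\cap\mathbb R_{\ge0}^V$ is a compact manifold with corners, homeomorphic with its faces to the polytope dual to $K$. The form $\Omega$ has simple poles along the divisors $\{u_v=0\}$, and no other zeros or poles on $Y$.

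The *weight* of a divisor $D$ on any model of $Y$ is the vector $(\operatorname{ord}_Du_v)_v\in\mathbb Z^V$. Let $\tau$ be a triangle of $K$, lying in the facets $\sigma=\tau\cup\{a\}$ and $\sigma'=\tau\cup\{b\}$. It defines a boundary curve $C_\tau\cong\mathbb P^1$ in $\overline Y$, on which $u_a+u_b=1$. At $u_a=\infty$ this curve crosses one more boundary divisor $D_\tau$, along which $\Omega$ has order zero.

Let $m_\tau$ be the weight of $D_\tau$. If $a,b$ belong to a block $[k]$, it is $-1$ on all vertices of that block. Otherwise $a,b$ are the diagonals of a quadrilateral. Then $m_\tau$ is $-1$ at $a$ and $b$, and $+1$ at those sides of the quadrilateral which are diagonals of the polygon. All other entries vanish.

### 2.2 Stanley–Reisner rings

Let $A=\mathbb C[K]$ be the Stanley–Reisner ring. The monomial $x^p$ has *weight* $p\in\mathbb N^V$ and *degree* $d\cdot p$.

**Lemma 2.2.** *We have $T^2(A)=0$. Every nonzero weight space of $T^1(A)$ is one-dimensional, of weight $m_\tau+c$ for some triangle $\tau$ and some $c\in\mathbb N^\tau$.*

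*Proof.* Since $T^i(A'\otimes A'')=T^i(A')\otimes A''\oplus A'\otimes T^i(A'')$, it suffices to treat one block. For $[k]$ the ring is a hypersurface, and $T^1$ is spanned by the monomials which omit at least two variables. This gives the assertion.

For a polygon, $T^2=0$ is the main theorem of [10]. By [3], a weight of $T^1$ has the form $m^+-m^-$, where $m^+$ is supported on a face, and $m^-$ is squarefree and involves at least two vertices of the link of that face. The ideal is generated by quadrics, so the class is $x_ax_b\mapsto x^{m^+}$ for two crossing diagonals $a,b$.

Cut the polygon along the support of $m^+$. If the piece containing $a,b$ were not a quadrilateral, it would have a third diagonal $v$ crossing one of them, say $a$. Then $x_vx^{m^+}\neq0$, which violates the syzygy between $x_ax_b$ and $x_ax_v$. ∎

Let $I_0$ be the set of weights $m$ of $T^1(A)$ with $d\cdot m=0$. The graded ring $A$ has a torus-equivariant versal deformation over $\mathbb C[[t_m:m\in I_0]]$. The Hilbert scheme of graded quotients of $\mathbb C[x_v]$ is smooth at $A$. Let $\mathcal H$ be its unique component through $A$.

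**Definition 2.3.** Suppose that $\mathcal H$ contains the coordinate ring of a smooth Calabi–Yau 3-fold $X$. A *generic deformation* of $X$ is the fiber of the versal family over an injective homomorphism $\mathbb C[[t_m]]\to\Lambda$.

Thus a generic deformation is a geometric generic member of $\mathcal H$. It is a smooth Calabi–Yau 3-fold with the same invariants as $X$.

Put $\mathcal X=[(\operatorname{Spec}A\setminus0)/\mathbb G_m]$. This stack is Gorenstein with trivial dualizing sheaf, and $H^1(\mathcal O(k))=H^2(\mathcal O(k))=0$ for all $k$. Its components correspond to the facets $\sigma$. Each contains an open torus with trivial stabilizers.

**Lemma 2.4.** *We have $HH^2(\mathcal X)=\bigoplus_{m\in I_0}T^1(A)_m\oplus B$, where $B=\operatorname{Hom}(\Omega^2_{\mathcal X},\mathcal O)$. Every element of $B$ restricts to an invariant bivector field on each open torus. In particular, $B$ has weight zero.*

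*Proof.* We have $HH^*=\operatorname{Ext}^*(\Delta^*\Delta_*\mathcal O,\mathcal O)$. The complex $\Delta^*\Delta_*\mathcal O$ has a summand for each of the stabilizer elements $\pm1$.

The summand for $-1$ lies in degrees $\le0$. It is supported on the substack $\mathcal X^{\rm ev}$ defined by $K^{\rm ev}$, and its zeroth cohomology is $\mathcal O_{\mathcal X^{\rm ev}}$. This substack has codimension at least two. Hence the contribution to $HH^2$ is
$$\operatorname{Ext}^2(\mathcal O_{\mathcal X^{\rm ev}},\mathcal O)=H^1(\mathcal O_{\mathcal X^{\rm ev}})^\vee=H^1(K^{\rm ev};\mathbb C)^\vee=0.$$

By the decomposition theorem of [9], the other summand contributes $H^2(\mathcal O)\oplus\operatorname{Ext}^1(\mathbb L_{\mathcal X},\mathcal O)\oplus B$. The first term vanishes. The second is the degree zero part of $T^1(A)$, since $A$ has depth four.

Finally, derivations preserve the singular locus. So an element of $B$ is logarithmic on each toric component, and is therefore invariant. ∎

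### 2.3 Fukaya categories

Let $M$ be a compact Kähler Calabi–Yau 3-fold. We use the $A_\infty$ category which [2] assigns to a finite collection of graded spin Lagrangians in general position, equipped with bounding cochains. It is independent of the auxiliary choices. Its operations are sums over classes of stable holomorphic polygons, weighted by $q^{\rm area}\in\Lambda$. We always use the integrable complex structure. We need three facts.

**(F1)** The open-closed map $HH_{*-3}\to H^*(M;\Lambda)$ carries the Mukai pairing to the Poincaré pairing, up to sign (the Cardy relation). If its image contains $1$, it is an isomorphism, and the collection split-generates every other object [2]. We then denote the split closure by $D^\pi\mathrm{Fuk}(M,\omega)$.

**(F2)** A Lagrangian torus of Maslov class zero, on which an antisymplectic involution of $M$ acts by inversion, admits a bounding cochain [29, Corollary 1.7].

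**(F3)** Polygons in an affine open set on which the form and the Lagrangians are exact have no bubbles. They define the usual exact Fukaya category [24] of that open set.

We also use the following standard device. Let $W$ be a smooth affine variety with a holomorphic volume form, and let $\psi_W$ be the exhausting potential given by an ample divisor at infinity. Let $\psi$ be any strictly plurisubharmonic function on $W$, and fix a compact set. By taking a regularized maximum, we find a strictly plurisubharmonic function equal to a small positive multiple of $\psi$ near the compact set, and to $\psi_W$ plus a constant near infinity.

The potentials with this behavior at infinity form a convex set. Moser's method identifies any two of them by a compactly supported exact symplectomorphism, unique up to Hamiltonian isotopy. Hence there is a single exact Fukaya category $\mathcal F(W)$ containing every closed graded spin submanifold which is an exact Lagrangian for some $\psi$. A smooth family of such pairs $(L_s,\psi_s)$ consists of isomorphic objects.

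## 3 List of mirror pairs

Let $\gamma_n$ be the graph with edges $\{i,i+2\}$. We write other graphs as cycles.

| $X$ | cellular datum | $K^{\rm ev}$ |
|---|---|---|
| $\mathbb P^{r+3}(k_1,\dots,k_r)$ | $[k_1]\times\dots\times[k_r]$ | empty |
| $G(2,5)(1^2,3)$ | $\gamma_5\times[3]$ | empty |
| $G(2,5)(1,2^2)$ | $\gamma_5\times[2]\times[2]$ | empty |
| $G(2,6)(1^4,2)$ | $\gamma_6\times[2]$ | empty |
| $OG(5,10)(1^6,2)$ | $(024153)\times[2]$ | a point |
| $G(2,7)(1^7)$ | $\gamma_7$ | empty |
| $\boldsymbol\Sigma(1^9)$ | $(0241635)$ | an edge |
| $Z$ | $(0315264)$ | a path |
| $X_{25}$ | $\gamma_5\times\gamma_5$ | empty |

### 3.1 Degenerations

**Proposition 3.1.** *In each row, $\mathcal H$ contains the coordinate ring of a general $X$.*

*Proof.* Components of the Hilbert scheme are closed under Gröbner degeneration. So it suffices to find one member of the irreducible family of $X$ which reaches $A$ by successive Gröbner degenerations.

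Adjoining a variable $y=x_ax_b$ of degree two degenerates a Stanley–Reisner ring to that of the stellar subdivision along the edge $ab$. We may therefore replace $K$ by a complex in which the vertices with $d_v=2$ have been removed by reversing such subdivisions.

The ring of $G(2,n)$ degenerates to the Stanley–Reisner ring of the $n$-gon block with $n$ free variables adjoined. The ring of $OG(5,10)$ degenerates in the same way, with eight free variables, to the hexagon complex with one long diagonal removed as above [10, Section 3]. Divide the free variables into groups whose sizes are the degrees of the equations of $X$, and set the product of each group equal to zero. This settles the first six rows. It also settles $X_{25}$, a smooth Calabi–Yau 3-fold [15] which is a linear section of the join of two copies of $G(2,5)$.

For $n=7$, let $x_i$ and $y_j$ correspond to $\{i,i+1\}$ and $\{j-1,j,j+1\}$. For $J\subset\mathbb Z/7$, let $\mathfrak a_J$ be generated by
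$$x_{i-1}x_ix_{i+1},\qquad x_{j-1}x_j,\qquad y_jx_{j+1},\qquad y_jx_{j-2},\qquad y_jy_{j'},$$
where $i\in\mathbb Z/7$, $j,j'\in J$ and $j'-j\in\{1,2\}$. The ideal $\mathfrak a_\varnothing$ defines the boundary of the cyclic 4-polytope with seven vertices. Adding $j$ to $J$ subdivides the edge $x_{j-1}x_j$, and $J=\mathbb Z/7$ gives $K$. The number of facets is $14+3|J|$ plus the number of pairs in $J$ at distance three. We need $J=\{0,1,3,4,6\}$ for $\boldsymbol\Sigma$, with 33 facets, and $J=\{2,5\}$ for $Z$, with 21.

The variety $\boldsymbol\Sigma$ has dimension 12 and degree 33. In Galkin's description (see [14, 21]) it is given in $\mathbb P(\wedge^2\mathbb C^6\oplus\mathbb C^{6*})$ by $p\wedge p=0$ and $\sum_jp_{ij}v_j=0$. Order monomials by giving $p_{ij}$ the value $\sqrt{|i-j|}$, giving $v_1,v_6$ the same large value, and giving the other $v_j$ the value zero. The leading terms are the 15 crossing products $p_{ik}p_{jl}$ with $i<j<k<l$, the products $p_{i6}v_6$ for $i\le3$, and the products $p_{1i}v_1$ for $i\ge4$. They generate $\mathfrak a_J$ under the identification
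$$(x_0,\dots,x_6)=(p_{24},p_{13},v_1,p_{16},v_6,p_{46},p_{35}),\qquad (y_0,y_1,y_3,y_4,y_6)=(p_{25},p_{14},p_{26},p_{15},p_{36}).$$
This ideal is radical and unmixed, with the dimension and degree of $\boldsymbol\Sigma$. Hence it is the whole initial ideal. Now set the nine remaining variables equal to zero.

The 3-fold $Z$ is defined by $\mathsf Aw=0$ and $\operatorname{Pf}\mathsf A=0$, where $\mathsf A$ is a skew $6\times6$ matrix and $w$ a vector, both of linear forms in nine variables. The generic ideal of this form is perfect of codimension five and degree 21, and a general $Z$ is smooth [13, 16]. Take $w=(0,x_1,y_2,y_5,x_5,0)$. Take $\mathsf A$ with superdiagonal $(x_2,x_0,x_3,x_6,x_4)$ and no other entries above the diagonal. The equations become
$$x_1x_2,\quad x_0y_2,\quad x_3y_5-x_0x_1,\quad x_3y_2-x_5x_6,\quad x_6y_5,\quad x_4x_5,\quad x_2x_3x_4.$$
Their ideal contains $x_6x_0x_1$ and $x_5x_6x_0$. If $y_2,y_5$ are the largest variables, the initial ideal therefore contains $\mathfrak a_J$. So the codimension is five, and comparing degrees gives equality. ∎

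### 3.2 Mirror constructions

**Proposition 3.2.** *In the first seven rows, the conjectural mirror with parameter $x$ defined in [21, Section 5.1] is birational to $\{f=x\}\subset Y^\circ$.*

*Proof.* Let $F_k$ be the sum of the monomials attached to the edges of height $k$ in the bounded minuscule poset. The mirror is defined by dividing the heights into groups and requiring $\sum aF_k=1$ in each group, and $x$ is $a$ raised to the number of heights.

Rescaling all variables of one height changes two consecutive $F_k$ by inverse factors. Thus $F=\prod F_k$ is invariant under these rescalings, and the $s_k=aF_k$ may be taken as the complementary coordinates, subject to $\prod s_k=xF$. Each group of $k\ge2$ heights gives a block $[k]$. It remains to identify $1/F$ with the function of the polygon block. For projective spaces, $F=1$.

Put $P_1=(1+\alpha^{-1})(1+\alpha+\alpha\beta)$ and $P_2=1+\beta^{-1}+(\beta\xi)^{-1}$. With one variable for each box of the Hasse diagram, $F$ is as follows:
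$$\begin{aligned}
G(2,5)&:\ P_1(1+\beta^{-1}), & OG(5,10)&:\ P_1(1+\xi+\xi/\beta)(1+\xi^{-1}),\\
G(2,6)&:\ P_1P_2(1+\xi), & G(2,7)&:\ P_1P_2(1+\xi+\xi\eta)(1+\eta^{-1}),\\
&& \boldsymbol\Sigma&:\ P_1P_2(1+\eta+\eta\xi)(1+\eta^{-1}).
\end{aligned}$$
For $G(2,7)$, first replace $\xi$ by $\xi/(1+\eta)$. Whenever $P_2$ occurs, rescale $\beta$ so that $P_2$ becomes $1+\beta^{-1}$. Then put $z_{n-1}=\infty$, $g_i=z_i-z_{i-1}$, and
$$(g_1:g_2:\cdots)=(1:\alpha:\alpha\beta:\alpha\beta/\xi:\alpha\beta\eta^{\pm1}/\xi),$$
truncated to $n-2$ entries, with the plus sign for $G(2,7)$ and the minus sign for $\boldsymbol\Sigma$. Writing $g_{ij}=g_i+\dots+g_j$, we find that $F\prod g_i$ equals
$$g_{1,n-2}\prod_i g_{i,i+1},\qquad g_{12}g_{13}g_{24}g_{34},\qquad g_{12}g_{23}g_{14}g_{35}g_{45}$$
for $G(2,n)$, $OG(5,10)$ and $\boldsymbol\Sigma$ respectively. These are the graphs in the table, after lowering all labels by one in the last case. ∎

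**Proposition 3.3.** *For each row there is a smooth projective compactification $N$ of $Y^\circ$, defined over $\mathbb R$ together with all its boundary divisors, with the following properties.*

1. *The function $f$ extends to a morphism $N\to\mathbb P^1$, and $\operatorname{div}\Omega=-f^{-1}(0)$. The general fiber is a Calabi–Yau 3-fold.*
2. *For $o\in N$, let $C(o)\subset\operatorname{Pic}(N)_{\mathbb R}$ be the cone spanned by the boundary divisors not containing $o$. There is a nonempty open cone $\mathcal C$ of ample classes lying in the interior of every $C(o)$.*

*Proof.* Start with the product of the varieties $\mathbb P^{k-1}$ and $(\mathbb P^1)^n/\!/PGL_2$, where the linearization $\mu$ is generic and close to $(1,\dots,1)$. It is smooth. The zero and pole divisors $\Delta_0,\Delta_\infty$ of $f$ are anticanonical, and $\Delta_0=-\operatorname{div}\Omega$ is reduced.

Property (2) is clear for $\mathbb P^{k-1}$. At a point $o$ of the quotient, $C(o)$ is spanned by the vectors $\mathbf e_i+\mathbf e_j$ with $z_i\ne z_j$. Its interior consists of the positive vectors for which every set of coinciding points has less than half of the total. Stability says exactly that $\mu$ lies in this interior.

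We repeatedly blow up the transverse intersection of a component of $\Delta_0$ with a component of $\Delta_\infty$. Each time, we replace $\Delta_0$ and $\Delta_\infty$ by their pullbacks minus the exceptional divisor $E$. They remain anticanonical, and $\operatorname{div}\Omega=-\Delta_0$ still holds.

At most three points $z_i$ can coincide. So $\Delta_0+\Delta_\infty$ fails to have normal crossings only where three points coincide and all three of their diagonals occur in it. First blow up those triple loci which involve both $\Delta_0$ and $\Delta_\infty$. They are disjoint or transverse, and $\Delta_0$ stays reduced. The only other triple locus occurs for $\gamma_6$, say $z_0=z_2=z_4$. It meets only the two components of $\Delta_0$ coming from the block $[2]$, and we blow up their intersections with $\{z_0=z_2\}$.

Now $\Delta_0+\Delta_\infty$ has normal crossings along $\Delta_0$, with irreducible strata, and further blow-ups preserve this. Fix a component of $\Delta_0$. Each blow-up on it lowers by one the total multiplicity of the components of $\Delta_\infty$ meeting it. Treating the components in turn, we make $\Delta_0$ and $\Delta_\infty$ disjoint. Then $f$ is a morphism with anticanonical fibers. Since $N$ is rational, the general fiber is connected and has $H^1(\mathcal O)=0$. This proves (1).

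It remains to see that (2) survives each blow-up $\pi$. Given a point $o'$ over $o$, one of the two divisors cutting out the center, say $H$, has strict transform missing $o'$. So $C(o')$ contains $\pi^*C(o)$ and $\pi^*H-E$. For small $\epsilon>0$, the ample class
$$\pi^*\mu-\epsilon E=\pi^*(\mu-\epsilon H)+\epsilon(\pi^*H-E)$$
therefore lies in its interior. ∎

Put $M=f^{-1}(x)$ for a small $x>0$, and $U=M\cap Y^\circ$. The residue of $\Omega$ is a holomorphic volume form on $M$. Let $D_i$ ($i\in I$) be the boundary divisors dominating $\mathbb P^1$, with weights $m_i$. We use the same letters for their restrictions to $M$.

By (2), a very general class of $\mathcal C$ restricts to $\sum\lambda_iD_i$, where the $\lambda_i$ are positive and linearly independent over $\mathbb Q$. Applying (2) at a general point of $D_i$ gives a second representative $\sum\nu_jD_j$ with
$$\nu_i=0,\qquad \nu_j>0\ \ (j\neq i),\qquad \lambda_j-\nu_j=\mathsf c\cdot m_j\ \text{ for some }\mathsf c\in\mathbb R^V.\tag{3.1}$$
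Let $N_i\subset N$ be the complement of all boundary divisors other than $D_i$. It is the complement of an ample divisor, so $N_i$ and $U_i=M\cap N_i$ are affine.

**Lemma 3.4.** *Let $m=m_\tau+c\in I_0$. There is a divisor $D_m$ among the $D_i$ which has weight $m$. The functions*
$$y=u_a/u_b,\qquad \zeta_v=u_vu_b^{m_v}\quad(v\in\tau)$$
*are units on $N_m$. For small $\epsilon_0$, they identify an open subset of $N_m$ with $\{0<|y|<2,\ 0<|\zeta_v|<\epsilon_0\}$. This subset contains all points of $Y^\circ$ near the vertex $\sigma$ of $Q$. On it, $f/(y^{d_a}\prod\zeta_v^{d_v})$ extends to a unit on the polydisc.*

*Proof.* Near $C_\tau\setminus\{u_b=0\}$, the variety $\overline Y$ has coordinates $\eta=1/u_b$ and $\zeta_v^0=u_vu_b^{(m_\tau)_v}$, with $D_\tau=\{\eta=0\}$. Pass to the blow-up chart given by $\zeta^0_v=\eta^{c_v}\zeta_v$. Since $y=\eta-1$ on $\{\zeta=0\}$, the functions $y,\zeta_v$ are coordinates near this curve. The divisor $\{\eta=0\}$ has weight $m$, and $\Omega$ has order zero along it. The statement on $f$ follows from $d\cdot m=0$.

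In particular, $f$ is nonconstant on this divisor. By Proposition 3.3(1), its discrepancy over the smooth variety $N$ is zero, so it is a divisor $D_m$ of $N$. Every regular function on $N_m$ is regular on the part of the chart where $y\prod\zeta_v\neq0$. Hence this part maps to the affine variety $N_m$. The map is birational and preserves $\Omega$, so it is an open embedding. ∎

## 4 Lagrangian spheres and tori

### 4.1 Construction

Put $\rho_v=-\log|u_v|$ and $\ell=-\log x$. Give $(\mathbb C^*)^V$ the flat Kähler form with potential $\psi_0=\frac12\sum\rho_v^2$. We first straighten $U$ near $Q$, by a version of the tropical localization of [1].

Fix a small $\epsilon>0$, and then take $\ell$ large. Let $\chi$ be a cut-off function equal to $0$ on $[0,\epsilon]$ and to $1$ on $[2\epsilon,\infty)$, with $0\le\epsilon\chi'\le2$. For $s\in[0,1]$ put $\kappa_s(u)_v=(1-s+s\chi(|u_v|))u_v$. In a fixed neighborhood of $Q$, define
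$$Y^s=\kappa_s^{-1}(Y),\qquad U^s=Y^s\cap\Big\{\prod u_v^{d_v}=x\Big\}.$$

Near each point of $Q$, the variety $Y$ is a graph over four coordinates, which include all those vanishing at the point. Then $Y^s$ is the graph of the same function composed with $\kappa_s$. In logarithmic coordinates it is within $O(\epsilon)$ of $Y$ in the $C^1$ sense. On $U^s$ some coordinate $u_v$ is smaller than $\epsilon$, and the derivative of $\log f$ with respect to $\log u_v$ is $d_v+O(\epsilon)$. So the $U^s$ are symplectic submanifolds, moving with speed $O(\epsilon)$ uniformly in $\ell$.

On $Y^1$, a coordinate of modulus less than $\epsilon$ can be varied freely in that disc. The nonnegative part $Q^1$ of $Y^1$ is isotopic to $Q$, and $L_0=Q^1\cap U^1$ is a Lagrangian 3-sphere. Let $\Xi\subset U^1$ be the compact set obtained from $L_0$ by rotating coordinates of modulus at most $\epsilon/2$.

Symplectic parallel transport in $s$ embeds a neighborhood of $\Xi$ into $U$. This embedding is exact and commutes with complex conjugation. We use it to regard $\Xi$ as a subset of $U$. Where $\rho_v\ge\ell/100$ for all vertices $v$ of a facet, it tends to the identity in $C^\infty$ as $\ell\to\infty$.

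Choose a smooth function $h$ with $h=0$ on $(-\infty,0]$, $h''>0$ on $(0,\infty)$, and $h'(1)=1$. The function
$$H(\rho)=\min_{c\in\mathbb R}\Big(c+\sum_vh(\rho_v-cd_v)\Big)$$
is smooth and convex. Its gradient is $w_v=h'(\rho_v-cd_v)$, where $c$ is determined by $d\cdot w=1$. On $L_0$ we have $\rho_v\le cd_v+1$ and $d\cdot\rho=\ell$, so $c\ge\ell/100$. Thus $w_v\ne0$ only for very small coordinates $u_v$. For $k\in\mathbb Z$ we obtain a Lagrangian sphere
$$L_k=\big\{\big(u_v\exp(2\pi\sqrt{-1}\,kw_v)\big)_v:\ u\in L_0\big\}\subset\Xi .$$

Let $\sigma$ be a facet, and let $o\in L_0$ satisfy $\rho_v\ge\ell/100$ for $v\in\sigma$. Rotating these four coordinates sweeps out a Lagrangian torus $T(o)\subset\Xi$. It meets each $L_k$ transversally in one point. Let $T_\sigma$ be the torus for which $\rho_v$ is proportional to $d_v$ on $\sigma$. It is exact for $\psi_0$, and conjugation acts on it by inversion.

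Along $\Xi$, the real tangent vectors in logarithmic coordinates form a Lagrangian plane field. The volume form is nearly real on it, so it is graded. Scaling the derivative of $kw$ to zero deforms $TL_k$ to this field, which gives a grading of $L_k$. All planes in this homotopy are transverse to the tori $T(o)$. So we can grade $T(o)$ such that every $HF^*(L_k,T(o))$ lies in degree zero.

By Section 2.3, we can choose a Kähler form $\omega$ in the class $\sum\lambda_iD_i$, reversed by conjugation, whose potential on $U$ is a multiple of $\psi_0$ near $\Xi$. By (3.1), $\omega$ also has a potential on each $U_m$.

A point of $L_i\cap L_j$ has a weight $p=(j-i)w\in\mathbb Z^V$. Consider a polygon with boundary on the spheres, inputs of weights $p_1,\dots,p_r$, and intersection numbers $e_i$ with the $D_i$. By the argument principle, its output has weight
$$p_1+\dots+p_r+\sum_ie_im_i.\tag{4.1}$$
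We use the convention that minima of generating functions have degree zero. The opposite convention replaces $L_k$ by $L_{-k}$.

### 4.2 Floer cohomology

**Proposition 4.1.** *Let $W$ be $U$, or $U_m$ with $m\in I_0$, and let $i<j$.*

1. *In $\mathcal F(W)$, the group $HF^*(L_i,L_j)$ lies in degree zero. It has a basis $\theta_p$ indexed by the monomials $x^p\in A$ of degree $j-i$.*
2. *Let $p$ be supported in a facet $\sigma$. If $W=U_m$, assume that $\sigma$ contains the triangle $\tau$ of Lemma 3.4. Then, for every rank one local system on $T_\sigma$, multiplication by $\theta_p$ is an isomorphism $HF^0(L_j,T_\sigma)\to HF^0(L_i,T_\sigma)$.*

*Proof.* Put $k=j-i$. The two spheres meet over the sets $Z_p=\{kw=p\}\subset L_0$, where $x^p$ is a monomial of $A$ of degree $k$. We first show that each $Z_p$ is contractible.

Let $S$ be the support of $p$, and define $a_v\in(0,1]$ by $h'(a_v)=p_v/k$ for $v\in S$. The conditions defining $Z_p$ are $\rho_v=cd_v+a_v$ for $v\in S$, and $\rho_v\le cd_v$ for $v\notin S$. Eliminate $c$ using $d\cdot\rho=\ell$, and set the coordinates in $S$ equal to zero. This identifies $Z_p$ with the subset
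$$\Big(\sum_{v\in S}d_v^2\Big)\max_{v\notin S}\frac{\rho_v}{d_v}+\sum_{v\notin S}d_v\rho_v\le\ell-\sum_{v\in S}d_va_v$$
of the open face of $Q^1$ labelled by $S$. The left side is proper. Outside a compact set, it strictly decreases along a vector field pointing into the face. So for large $\ell$, independently of $k$ and $p$, the set $Z_p$ is a deformation retract of an open cell.

Near $Z_p$, the sphere $L_j$ is the image of $L_i$ under the time-one flow of $G=2\pi(kH-p\cdot\rho)+\text{const}$. By convexity we can choose the constant so that $G\ge0$, with equality exactly where $kw=p$. Choose a Weinstein chart for $L_i$ whose fibers are tangent to the imaginary directions. Near $Z_p$, the time-$t$ image of $L_i$ is the graph of $dF_t$, where $F_0=0$ and $\partial_tF_t=G\circ dF_t$. Therefore $F_1\ge0$, and $Z_p$ is both its zero set and its critical set.

The small sublevel sets of $F_1$ retract onto one another and shrink to $Z_p$. They are thus contractible submanifolds of $S^3$, hence balls. Inside such a ball, replace $F_1$ by a $C^1$-small function whose only critical point is a nondegenerate minimum, at any prescribed point of $Z_p$. This is a Hamiltonian isotopy of $L_j$. Our gradings differ along the linearized flow of $G$, so the remaining point has degree zero. Doing this for every $p$ proves (1).

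By (4.1), the line spanned by $\theta_p$ is independent of the choices when $W=U$. The same holds for $W=U_m$ and $p$ as in (2). Indeed, continuation maps can only add $em$ to the weight, with $e\ge0$, and $p+em$ has a negative entry at $a$ or $b$ if $e>0$.

For (2), take the point $o\in Z_p$ with $\rho_v=cd_v$ for $v\in\sigma\setminus S$. Put the minimum over $o$, using a Weinstein chart in which $T(o)$ is locally a fiber. The units of $W$ span $H^1(T_\sigma;\mathbb R)$; for $U_m$ this follows from Lemma 3.4. So each torus on a path from $T_\sigma$ to $T(o)$ becomes exact after adding a pluriharmonic function to the potential. Hence $T(o)\cong T_\sigma$ in $\mathcal F(W)$.

Now the three exact Lagrangians $L_i,L_j,T(o)$ pass through one point, and the product counts triangles with all corners at that point. Such triangles have area zero, so only the constant one occurs. Its linearized operator has index zero and no kernel, so it is regular. The product is therefore nonzero. ∎

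**Proposition 4.2.** *The full subcategory of $\mathcal F(U)$ on the $L_k$ is quasi-isomorphic to the full subcategory of $\operatorname{Perf}\mathcal X$ on the $\mathcal O(k)$, compatibly with weights.*

*Proof.* By (4.1), $\theta_p\theta_{p'}$ is a multiple of $\theta_{p+p'}$, and it vanishes unless $p+p'$ is supported on a face. In that case it is nonzero, by Proposition 4.1(2). To identify the algebra with $A$, we must rescale the generators $\theta_v^i\in HF^0(L_i,L_{i+d_v})$ so that they commute.

Choose bases of the lines $HF^0(L_i,T_\sigma)$, and let $\theta^i_v$ act by the scalar $c_\sigma(i,v)$ for $v\in\sigma$. Put $r_\sigma(i,v)=c_\sigma(i+1,v)/c_\sigma(i,v)$. For an edge $vv'$ with $d_v=d_{v'}=1$, the ratio of the two products of generators is $r_\sigma(i,v)/r_\sigma(i,v')$. These ratios form a 1-cocycle on the subcomplex spanned by the vertices of degree one. That subcomplex has $H^1(\,\cdot\,;\mathbb C^*)=0$ by Alexander duality, since $K^{\rm ev}$ is a forest. After rescaling generators and bases, we may thus assume $r_\sigma(i,v)=1$ whenever $d_v=1$.

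If $d_v=2$, then $r_\sigma(i,v)$ is the commutation constant of $v$ with any vertex of degree one in $\sigma$. Every triangle has such a vertex, so this number does not depend on $\sigma\ni v$. We rescale the $\theta_v^i$ to make it $1$. Now all generators commute.

The directed subcategory on the $L_k$ lies in degree zero, so it is formal. Its modules are complexes of graded $A$-modules. The Yoneda functor followed by sheafification gives a weight-preserving $A_\infty$ functor $\Phi$ from $\mathcal F(U)$ to complexes on $\mathcal X$. It sends $L_k$ to $\mathcal O(k)$, and is bijective on morphisms of degree zero between the spheres.

By Proposition 4.1(2), $\Phi(T_\sigma)$ is the structure sheaf $\mathcal O_o$ of a point in the open torus of the component $\sigma$. Changing the local system multiplies the action of $\theta_p$ by the holonomy along a path of weight $p$. So the local systems parametrize this torus isomorphically, and $\Phi\colon H^1(T_\sigma)\to\operatorname{Ext}^1(\mathcal O_o,\mathcal O_o)$ is bijective. Taking products, $\Phi$ is nonzero on $H^3(T_\sigma)$.

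By Poincaré duality, the generator of $H^3(T_\sigma)$ factors through $L_k$. Hence $\Phi$ is nonzero on both $HF^3(T_\sigma,L_k)$ and $HF^0(L_k,T_\sigma)$. By Serre duality, the composite $\mathcal O(k)\to\mathcal O_o\to\mathcal O(k)[3]$ is nonzero. So $\Phi$ is nonzero on $HF^3(L_k,L_k)$. Poincaré duality now makes $\Phi$ injective on every $HF^3(L_j,L_i)$, and the dimensions agree. ∎

### 4.3 Crossing a boundary divisor

**Proposition 4.3.** *Let $m\in I_0$, with $\tau,\sigma,\sigma'$ as in Lemma 3.4. In $\mathcal F(U_m)$, the product of the five generators $\theta_v$, $v\in\sigma\cup\sigma'$, is nonzero.*

*Proof.* It suffices to show that $T_\sigma\cong T_{\sigma'}$ in $\mathcal F(U_m)$, up to shift and local system. All five generators then act invertibly on one object, by Proposition 4.1(2).

Number the vertices of $\tau$ by $1,2,3$ so that $d_1=1$. In the chart of Lemma 3.4, solve the equation $f=x$ for $\zeta_1$. Then $(g_1,g_2,g_3)=(y,\zeta_2,\zeta_3)$ are coordinates on $U_m$ near the region where $|y|\le1$ and where $|\zeta_2|$, $|\zeta_3|$ and $x/|y^{d_a}\zeta_2^{d_2}\zeta_3^{d_3}|$ are small. The tori $\{\log|g_j|=c_j\}$ in this region form a connected family.

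Each of them is an exact Lagrangian for a suitable potential. Since the $g_j$ are units, the function $\varphi=\sum(\log|g_j|-c_j)^2$ is plurisubharmonic on all of $U_m$, and strictly so near the torus. Add a small multiple of $\psi_{U_m}$, cut off to vanish near the torus. The sum is strictly plurisubharmonic, and its differential vanishes along the torus. The same works for any $C^\infty$-close torus, after composing $\varphi$ with a small diffeomorphism supported in the chart. These choices can be made smoothly in compact families.

For large $\ell$, the torus $T_\sigma$ is $C^\infty$-close to a member of our family. The potentials for which a given torus is exact form a convex set. By Section 2.3, $T_\sigma$ is therefore isomorphic to the members with $|y|=1$.

Exchanging $a$ and $b$ replaces $(y,\zeta_v)$ by $(y^{-1},\zeta_vy^{m_v})$. This preserves the tori with $|y|=1$, so they are isomorphic to $T_{\sigma'}$ as well. ∎

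## 5 Mirror symmetry

### 5.1 The mirror map

Perturb $L_0,\dots,L_{10}$ into general position inside $U$. Form the category of Section 2.3 on $M$ with these spheres and the tori $T_\sigma$. The spheres are unobstructed, because $H^2(S^3)=0$.

All these Lagrangians are exact in $U$. After rescaling the generators by their actions, a polygon with intersection vector $e\in\mathbb Z^I$ is counted with the factor $q^{\lambda\cdot e}$. By positivity of intersections, $e$ lies in the monoid $P$ generated by $\mathbb N^I$ and the vectors $(C\cdot D_i)_i$ of curves $C\subset M$. The function $e\mapsto\lambda\cdot e$ is injective and proper on $P$, and positive away from zero. We call $\sum e_im_i$ the weight of $e$.

Let $R\subset\Lambda$ be the ring of series in the $q^{\lambda\cdot e}$, $e\in P$. Let $\mathcal A$ be a minimal model over $R$ of the subcategory of spheres. It respects weights as in (4.1). Let $\mathcal B$ be an equivariant minimal model of the category with objects $\mathcal O,\dots,\mathcal O(10)$ on the versal deformation of $\mathcal X$.

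By (F3) and Proposition 4.2, $\mathcal A$ and $\mathcal B$ deform the same category. This category split-generates $\operatorname{Perf}\mathcal X$, as one sees from the Koszul complex of four general elements of degree two. Its second Hochschild cohomology is therefore given by Lemma 2.4.

**Proposition 5.1.** *There are series $t_m=c_mq^{\lambda_m}+(\text{higher terms})$ in $R$, with $c_m\neq0$, such that $\mathcal A\cong\mathcal B(t)$.*

*Proof.* We construct each $t_m$ as a series of weight $m$, by induction on the exponents. Suppose that $\mathcal A$ and $\mathcal B(t)$ agree below the order $E=\lambda\cdot e$. Their difference at order $E$ is a Hochschild cocycle. Its class $\delta\in HH^2(\mathcal X)$ has the weight of $e$. If this weight is nonzero, then $\delta$ lies in $T^1(A)$ by Lemma 2.4, and we absorb it into $t$.

If the weight is zero, then $\delta\in B$. We claim that $\delta=0$. By (F2), $T_\sigma$ has a bounding cochain. It therefore defines an $\mathcal A$-module deforming the module of a point $o$ in the open torus of the component $\sigma$. Here we enlarge $R$ by the exponents of the bounding cochain.

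Below order $E$, this is also a $\mathcal B(t)$-module. So it is a deformation of $\mathcal O_o$, that is, the structure sheaf of a section through $o$. Since $o$ is a smooth point, the section extends to order $E$. The module thus extends to order $E$ over both $\mathcal A$ and $\mathcal B(t)$. The two obstruction classes differ by the image of $\delta$ in $\operatorname{Ext}^2(\mathcal O_o,\mathcal O_o)=\wedge^2T_o\mathcal X$, which is the value $\delta(o)$. Hence $\delta(o)=0$ for every $\sigma$, and $\delta=0$ by Lemma 2.4.

In both cases an $A_\infty$ isomorphism removes the remaining coboundary. These isomorphisms converge $q$-adically, giving $\mathcal A\cong\mathcal B(t)$.

To find the leading term of $t_m$, take $\nu$ as in (3.1) for $D_m$. If $e\in P$ has weight $m$, then $\lambda\cdot e-\lambda_m=\nu\cdot e$. Since $\nu$ is nonnegative and ample, $\nu\cdot e\ge0$ on $P$. Equality holds only if $e$ is a multiple of the basis vector of $D_m$, and every stable polygon in such a class lies in $U_m$. Thus $t_m=c_mq^{\lambda_m}+\cdots$.

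Suppose that $c_m=0$, and divide by the ideal of terms with $\nu\cdot e>0$. The quotient of $R$ is $\mathbb C[[q^{\lambda_m}]]$. No multiple $km$ with $k\ge2$ lies in $I_0$, because the entries of a weight of $T^1(A)$ are at least $-1$. So every $t_{m'}$ vanishes in the quotient, and $\mathcal A$ becomes a trivial deformation, compatibly with weights.

For $v\in\sigma\cup\sigma'$, the generator $\theta_v$ has a unique homogeneous lift, since adding a positive multiple of $m$ to its weight produces a negative entry. The product of these five generators is zero in $A$. It is therefore zero in the quotient of $\mathcal A$. By (F3), it vanishes in $\mathcal F(U_m)$, which contradicts Proposition 4.3. ∎

### 5.2 Proof of the main results

**Theorem 5.2.** *For every row of the table in Section 3, there is a generic deformation $X_\omega$ of $X$ and an equivalence*
$$D^\pi\mathrm{Fuk}(M,\omega)\simeq D^b\mathrm{Coh}(X_\omega)$$
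*sending $L_k$ to $\mathcal O(k)$ for $0\le k\le10$. Moreover, $h^{1,1}(M)=h^{2,1}(X)$ and $h^{2,1}(M)=1$.*

*Proof.* The valuations $\lambda_m$ of the $t_m$ are linearly independent over $\mathbb Q$. So distinct monomials in the $t_m$ have distinct valuations, and $\mathbb C[[t_m]]\to\Lambda$ is injective. By Proposition 3.1, the corresponding fiber $X_\omega$ is a generic deformation of $X$. In particular it is smooth. By Proposition 5.1, the spheres split-generate a subcategory equivalent to $D^b\mathrm{Coh}(X_\omega)$.

We finish with the automatic generation argument of [11, 23]. The subcategory is smooth and proper, so its Mukai pairing is nondegenerate [28]. By (F1), the open-closed map is injective. Since $HH_{-3}(X_\omega)\ne0$, its image contains $H^0(M;\Lambda)$. Applying (F1) again, the spheres split-generate, and $HH_{*-3}(X_\omega)\cong H^*(M;\Lambda)$. Comparing dimensions in degrees two and three gives the Hodge numbers. ∎

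All smooth fibers of $f$, with any Kähler forms in the given class, are symplectomorphic. So Theorem 5.2 does not depend on our particular choice of $x$ and $\omega$. Together with Proposition 3.2 and the following corollary, it proves Main results 1.1.

**Corollary 5.3.**

1. *The mirror $M$ of $\boldsymbol\Sigma(1^9)$ satisfies*
$$D^b\mathrm{Coh}(X_\omega)\simeq D^\pi\mathrm{Fuk}(M,\omega)\simeq D^b\mathrm{Coh}(Z_\omega),$$
*where $X_\omega$ and $Z_\omega$ are generic deformations of $\boldsymbol\Sigma(1^9)$ and $Z$. The two equivalences come from the points $x=0$ and $x=\infty$.*
2. *The split-closed Fukaya category of the mirror of $G(2,7)(1^7)$ is equivalent to the derived category of a smooth Pfaffian 3-fold of degree 14 over $\Lambda$.*

*Proof.* (1) Relabel the seven points so that the cycle $(0241635)$ becomes the standard one. The standard cycle then becomes $(0315264)$. So $1/f$ and $\pm f\Omega$ are the function and the form of the cellular datum of $Z$. The same $N$ and $\mathcal C$ satisfy Proposition 3.3 for this datum, and Theorem 5.2 applies at both ends.

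(2) For $X=G(2,7)(1^7)$, the Koszul complex and Bott's theorem give $H^1(X,T_{G(2,7)}|_X)=0$. Hence $X_\omega$ is itself a generic linear section of $G(2,7)$. Such a section is derived equivalent to the dual Pfaffian section [6, 19]. ∎

## References

[1] Abouzaid M., Homogeneous coordinate rings and mirror symmetry for toric varieties, *Geom. Topol.* **10** (2006).

[2] Abouzaid M., Fukaya K., Oh Y.-G., Ohta H., Ono K., Quantum cohomology and split generation in Lagrangian Floer theory, arXiv:2606.12257.

[3] Altmann K., Christophersen J.A., Deforming Stanley–Reisner schemes, *Math. Ann.* **348** (2010).

[4] Bai S., Haney S., On intrinsic homological mirror symmetry for toric degenerations, arXiv:2609.21720.

[5] Batyrev V.V., Ciocan-Fontanine I., Kim B., van Straten D., Conifold transitions and mirror symmetry for Calabi–Yau complete intersections in Grassmannians, *Nuclear Phys. B* **514** (1998).

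[6] Borisov L., Căldăraru A., The Pfaffian–Grassmannian derived equivalence, *J. Algebraic Geom.* **18** (2009).

[7] Brown F., Multiple zeta values and periods of moduli spaces $\overline{\mathfrak M}_{0,n}$, *Ann. Sci. Éc. Norm. Supér.* **42** (2009).

[8] Brown F., Irrationality proofs for zeta values, moduli spaces and dinner parties, *Mosc. J. Comb. Number Theory* **6** (2016).

[9] Buchweitz R.-O., Flenner H., The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah–Chern character, *Adv. Math.* **217** (2008).

[10] Christophersen J.A., Ilten N.O., Degenerations to unobstructed Fano Stanley–Reisner schemes, *Math. Z.* **278** (2014), arXiv:1102.4521.

[11] Ganatra S., Automatically generating Fukaya categories and computing quantum cohomology, arXiv:1605.07702.

[12] Ganatra S., Hanlon A., Hicks J., Pomerleano D., Sheridan N., Homological mirror symmetry for Batyrev mirror pairs, arXiv:2406.05272.

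[13] Huneke C., Ulrich B., Divisor class groups and deformations, *Amer. J. Math.* **107** (1985).

[14] Inoue D., Ito A., Miura M., Complete intersection Calabi–Yau manifolds with respect to homogeneous vector bundles on Grassmannians, arXiv:1607.07821.

[15] Kanazawa A., Pfaffian Calabi–Yau threefolds and mirror symmetry, *Commun. Number Theory Phys.* **6** (2012).

[16] Kapustka M., Rampazzo M., Samal P., The last Picard rank 1 double-mirror Calabi–Yau pair?, arXiv:2609.20704.

[17] Kontsevich M., Homological algebra of mirror symmetry, in Proceedings of the ICM (Zürich, 1994), Birkhäuser, 1995.

[18] Koževnikov D., Lagrangian skeleta of very affine complete intersections, arXiv:2510.23418.

[19] Kuznetsov A., Homological projective duality for Grassmannians of lines, arXiv:math/0610957.

[20] McCarthy D., Osburn R., Straub A., Sequences, modular forms and cellular integrals, arXiv:1705.05586.

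[21] Miura M., Minuscule Schubert varieties and mirror symmetry, *SIGMA* **13** (2017), 067, arXiv:1301.7632.

[22] Rødland E.A., The Pfaffian Calabi–Yau, its mirror, and their link to the Grassmannian $G(2,7)$, *Compositio Math.* **122** (2000).

[23] Sanda F., Computation of quantum cohomology from Fukaya categories, *Int. Math. Res. Not.* (2021).

[24] Seidel P., *Fukaya categories and Picard–Lefschetz theory*, European Mathematical Society, 2008.

[25] Seidel P., Homological mirror symmetry for the quartic surface, *Mem. Amer. Math. Soc.* **236** (2015).

[26] Sheridan N., Homological mirror symmetry for Calabi–Yau hypersurfaces in projective space, *Invent. Math.* **199** (2015).

[27] Sheridan N., Smith I., Homological mirror symmetry for generalized Greene–Plesser mirrors, *Invent. Math.* **224** (2021).

[28] Shklyarov D., Hirzebruch–Riemann–Roch-type formula for DG algebras, *Proc. Lond. Math. Soc.* **106** (2013).

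[29] Solomon J.P., Involutions, obstructions and mirror symmetry, *Adv. Math.* **367** (2020), arXiv:1810.07027.
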